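\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\def\NN{\mathbb{N}} \def\ZZ{\mathbb{Z}} \def\RR{\mathbb{R}}
\def\CC{\mathbb{C}} \def\FF{\mathbb{F}}
\def\fg{\mathfrak{g}} \def\fh{\mathfrak{h}} \def\fs{\mathfrak{s}}
\def\cA{\mathcal{A}} \def\cE{\mathcal{E}} \def\cK{\mathcal{K}}
\def\cL{\mathcal{L}} \def\cM{\mathcal{M}}
\def\ad{\mathrm{ad}\,}
\def\wick#1{{:}#1{:}}
\def\eref#1{Eq.~(\ref{#1})}
\newcommand{\claim}[2]{\par\medskip\noindent{\bf #1:} {\it #2}\par\medskip}
\newcommand{\step}[1]{\par\smallskip\noindent{\it #1}}
\def\qed{\hfill$\square$\par\medskip}

\begin{document}

\title{Conformal field theories with discrete twist spectrum are free}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a unitary conformal field theory with a stress tensor in $D\geq3$ dimensions is free unless its twists have a finite accumulation point. In particular, no interacting theory of this kind is rational. The main step is a proof, for every $D\geq3$, that a conserved current of spin greater than two is bilinear in decoupled free fields.
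\end{abstract}

\section{Introduction}

The behaviour of a conformal partial wave near the light cone is governed by its twist, the difference between scaling dimension and spin. In two dimensions, many interacting theories have only finitely many twists modulo integers, and this is a large part of what makes them solvable. One would like to know whether such theories exist in higher dimensions.

The question has been pursued furthest for theories with global conformal invariance (GCI), whose correlation functions are rational \cite{NT}. Scalar GCI fields of dimension two in $D=4$ are built from free fields \cite{NST,NRT}. For fields of higher dimension, the linear constraints admit 6-point structures which free fields cannot produce \cite{NRT}. Neumann, Rehren and Wallenhorst \cite{NRW} developed partial wave methods to test these structures for positivity, as candidates for a nontrivial theory.

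\medskip

We settle the question for theories with a stress tensor, in every dimension $D\geq3$, and without assuming rational correlations. Our main result (Theorem~2) is that \emph{a theory with only finitely many distinct twists below $2D+4$ is free: all its fields have the correlation functions of Wick polynomials in finitely many free massless fields.} Thus the scaling dimensions of an interacting theory take infinitely many values modulo integers.

This rests on a conformal version of the Coleman--Mandula theorem (Theorem~1): \emph{every conserved current of spin $s\geq3$ is bilinear in free massless fields, whose stress tensor decouples from the rest of the stress tensor.}

\medskip

Maldacena and Zhiboedov \cite{MZ} derived the freeness of the correlations of the currents in $D=3$, at a physical level of rigour, assuming for their main result that there is only one current of spin two. They conjectured that all scaling dimensions are then integers or half-integers. Alba and Diab \cite{AD} extended the argument to $D>3$ under the same assumption; in odd dimensions they could not exclude a further solution which corresponds to no known theory. The algebras of charges were studied in \cite{BPST}, and Stanev \cite{St} showed that rational correlations of up to six stress tensors in $D=4$ are combinations of free ones. Theorem~1 needs no uniqueness assumption, excludes the additional solution, and proves the conjecture just mentioned.

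The link between currents and twists is the light-cone bootstrap \cite{FKPS,KZ}, which predicts that stress tensor exchange produces small anomalous dimensions at large spin. The existence of the large spin families was proved in \cite{PQR,vR}. We need the stronger fact that their twists are not all equal to the limit, and prove it here.

\medskip

We use neither explicit partial waves nor a classification of 3-point functions. Sect.~\ref{Charges} derives a restriction on conserved charges from positivity. In Sect.~\ref{Partons}, this restriction forces the charges of a higher spin current to generate a family of harmonic oscillators. Their zero-point energies add up to at most the twist, and so every state splits into finitely many constituents. In Sect.~\ref{Ward} we solve the Ward identities for any number of points by means of the density theorem for simple modules. The free fields are identified in Sect.~\ref{Free}, and Sect.~\ref{Twist} contains the application to the twist spectrum.

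\section{Currents and their charges}
\label{Charges}

Let $D\geq3$ and $n=D-2$. The complexified conformal Lie algebra $\fg=so(D+2,\CC)$ has generators $P_\mu$, $K_\mu$, $M_{\mu\nu}$ and the dilation $H$, with $[K_\mu,P_\nu]=2(\delta_{\mu\nu}H-M_{\mu\nu})$. By a \emph{theory} we mean the usual data of the Euclidean bootstrap, cf.\ \cite{KQR}.

\begin{itemize}
\item[(A)] The space $V$ of local fields, or states of finite energy, is a unitary $\fg$-module with $P_\mu^*=K_\mu$, on which the rotations integrate to $SO(D)$. The operator $H$ is diagonalizable and has finitely many eigenvalues, counted with multiplicity, below any bound. The vacuum $\Omega$ spans the invariant vectors.
\item[(B)] There are multilinear correlation functions $\langle v_1(x_1)\cdots v_k(x_k)\rangle$, $v_i\in V$. They are real analytic at distinct points of $\RR^D$, permutation symmetric and conformally covariant, with $(P_\mu v)(x)=\partial_\mu v(x)$ and $\Omega(x)=1$.
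\item[(C)] For distinct points in the unit ball there are vectors $v_1(x_1)\cdots v_k(x_k)\Omega$ in the completion of $V$, with $v(0)\Omega=v$. Their scalar products are the correlation functions in which the fields of the left vector are replaced by their conjugates and reflected in the unit sphere.
\item[(D)] There is a stress tensor $T\neq0$, that is, a real conserved current of spin two whose charges are the generators of $\fg$.
\end{itemize}

Axiom (C) is the convergence of the operator product expansion, and with (A) it implies the cluster property. If there are Fermi fields, $V$ is the bosonic part. Parity invariance is not assumed. A GCI theory with finite-dimensional energy eigenspaces satisfies (A)--(C) \cite{N}.

We call a theory \emph{free} if there is a linear map from $V$ to the Wick polynomials in finitely many free massless fields and their derivatives, which preserves all correlation functions and takes $T$ to the free stress tensor.

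\medskip

Rotation types are labelled by highest weights $\sigma=(\sigma_1,\sigma_2,\dots)$, with Casimir $C(\sigma)=\sum_i\sigma_i(\sigma_i+D-2i)$. A primary (a vector killed by all $K_\mu$) of dimension $\Delta$ and type $\sigma$ has \emph{twist} $\Delta-\sigma_1$. Consider $D$-tuples $(j_\mu)$ of vectors of dimension $\Delta$ and type $\sigma$. On the component $\rho$ of $\CC^D\otimes\sigma$, the matrix $([K_\mu,P_\nu])$ has the familiar eigenvalue
\begin{equation}\label{gram}
\gamma(\rho)=2\Delta+C(\rho)-C(\sigma)-D+1\;\geq\;2(\Delta-\rho_1-D+1).
\end{equation}

A \emph{current of spin $s\geq1$} is a symmetric traceless primary $J$ of rank $s$ and dimension $s+n$; it is conserved. More generally, let $j_\mu(x)$ be any conserved finite combination of local fields with polynomial coefficients. Its \emph{charge} is the operator $X$ on $V$ given by
$$\langle w,Xv\rangle=\oint_{|x|=1}dS_\mu\,\langle w,j_\mu(x)v\rangle .$$
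The flux of $j$ around an insertion $v(x)$ replaces $v$ by $X^xv$, where $X^x=e^{-x\cdot\ad P}X$.

The charges of $J$ are obtained by contracting $J$ with the conformal Killing tensors of rank $s-1$. These form the irreducible $\fg$-module of highest weight $(s-1,s-1,0,\dots)$ \cite{E}. They kill $\Omega$, and for real $J$ they are closed under adjoints by (C). Hence their flux at infinity vanishes, and Gauss' theorem gives the Ward identity
\begin{equation}\label{ward}
\sum_i\langle v_1(x_1)\cdots(X^{x_i}v_i)(x_i)\cdots v_k(x_k)\rangle=0 .
\end{equation}

\emph{Until the end of Sect.~\ref{Free} we fix a real current $J\neq0$ of spin $s=m+1\geq3$.} Let $\fh$ be the Lie algebra generated by $\fg$ and the charges of $J$. It is a sum of finite-dimensional $\fg$-modules, and \eref{ward} holds for all $X\in\fh$. By the Ward identity, the commutator of $X$ with the charge of $j$ is the charge of $(X^xj_\mu)(x)$. So all elements of $\fh$ are charges. Since $\fh$ contains $H$ and is closed under adjoints, $V$ is an orthogonal sum of irreducible $\fh$-modules.

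\claim{Proposition 1}{The highest weight of every irreducible $\fg$-submodule of $\fh$ has its first two entries equal.}

\noindent{\it Proof.} Let the highest weight be $(d,\rho)$. The highest weight vector raises $H$ by $d$ and has rotation type $\rho$, where $\rho_1\leq d$. Write it as the charge of a homogeneous current of type $\rho$ whose polynomial degree $k$ is minimal. The coefficients $(j_\mu)$ of the monomials of degree $k$ have dimension $d+k+D-1$ and satisfy $P_\mu j_\mu=0$.

Adding the divergence of an antisymmetric tensor does not change the charge. We may therefore assume that these coefficients are orthogonal to all $(P_\nu b_{\mu\nu})$ with antisymmetric $b$, that is, $K_\mu j_\nu=K_\nu j_\mu$. By minimality they do not all vanish. Take a nonzero component $(j_\mu)$ of some type $\rho'$. This type occurs in $\rho\otimes S^k\CC^D$, so $\rho'_1\leq\rho_1+k$. By \eref{gram},
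$$0=\|P_\mu j_\mu\|^2=\langle j_\mu,[K_\mu,P_\nu]j_\nu\rangle+\sum_{\mu,\nu}\|K_\mu j_\nu\|^2\geq2(d+k-\rho'_1)\|j\|^2 .$$
Hence $d\leq\rho_1$. \qed

The next statement relates $J$ to $T$. Part (b) is a form of an observation in \cite{MZ}.

\claim{Proposition 2}{(a) If $X$ is a charge of $J$ with constant Killing tensor, then $XT_{\mu\nu}\in\sum_\rho P_\rho V$. (b) $J$ lies in the $\fh$-module generated by the vectors $XT_{\mu\nu}$, where $X$ runs through all charges of $J$.}

\noindent{\it Proof.} For a primary $\Psi$, the function $\langle\Psi,T_{\mu\nu}(x_1)J_{\rho b}(x_2)\Omega\rangle=G_{\mu\nu,\rho b}(x_1-x_2)$ is translation invariant and homogeneous. Here $b$ stands for $s-1$ indices.

(a) If $\Psi$ has the dimension $D+m$ of $XT$, then $G$ has degree $1-D$ and is locally integrable. Its divergence in $\mu$ is $\pm\langle\Psi,P_\nu J_{\rho b}\rangle\,\delta=0$. Its divergence in $\rho$ is $\pm\langle\Psi,X_bT_{\mu\nu}\rangle\,\delta$, where the $X_b$ are the charges in question. As $\partial_\mu$ must annihilate this too, $X_bT_{\mu\nu}$ is orthogonal to all primaries.

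(b) Let $\Psi$ be the projection of a component of $J$ onto the orthogonal complement of the module. It is primary, and $G$ has degree $-D$. Extend $G$ to a distribution, by subtracting from the test function its value at $0$ inside the unit ball. Then
$$\partial_\mu G_{\mu\nu,\rho b}=Y_{\kappa\nu,\rho b}\,\partial_\kappa\delta,\qquad
\partial_\rho G_{\mu\nu,\rho b}=Z_{\mu\nu,\kappa b}\,\partial_\kappa\delta ,$$
where $-Y$ and $-Z$ are the fluxes of $x_\kappa G$. The linear conformal Killing tensors form the complement of the symmetric traceless tensors in the indices $\kappa b$. By the choice of $\Psi$, therefore, $Z$ is symmetric traceless in $\kappa b$.

Replace $G$ by $G-Z\delta$. This makes $Z$ vanish and does not change the trace $Y_{\nu\nu,\rho b}$. Now $\partial_\rho\partial_\mu G=0$ says that $Y$ is antisymmetric in $\kappa,\rho$. It is also symmetric in $\rho$ and the indices $b$, so $Y=0$. But the trace is $\pm\langle\Psi,HJ_{\rho b}\rangle$ by (D). Hence $\Psi=0$. \qed

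\section{Decomposition into massless constituents}
\label{Partons}

Let $S$ generate the rotations in the $1$-$2$-plane. Put $L=\frac12(H+S)$, and let $\tau=H-S$ be the twist operator. We use the translations $P=\frac12(P_1+iP_2)$, $P_+=-(P_1-iP_2)$ and $B_i=P_{i+2}$ ($i=1,\dots,n$), with $[S,P]=P$. Then $P_\mu P_\mu=B^2-2PP_+$. There are complex rotations $A_i$ and $N_i$ such that
$$[A_i,B_j]=\delta_{ij}P,\quad[A_i,P_+]=B_i,\quad[N_i,P]=B_i,\quad[N_i,B_j]=\delta_{ij}P_+ .$$
The eigenspaces of $\ad L$ in $\fg$ are as follows.
\begin{itemize}
\item $\fg_1=\CC P$ and $\fg_{-1}=\CC K$, where $K=P^*$ and $[K,P]=2L$.
\item $E:=\fg_{1/2}$ is spanned by the $A_i$, of twist $-1$, and the $B_i$, of twist $1$. We write $[u,v]=\omega(u,v)P$ for $u,v\in E$.
\item $\fg_{-1/2}$ consists of elements $\hat v$ ($v\in E$) with $[\hat v,P]=v$. For instance, $\hat B_i=N_i$.
\item $\fg_0=\CC L\oplus\fs\oplus so(n)$. Here $\fs\cong sl_2$ is spanned by $P_+$, $\tau$ and a special conformal generator $K_+$, with $[K_+,P_+]=\tau$ and $[K_+,B_i]=A_i$.
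\end{itemize}
The vectors killed by $E$ in a finite-dimensional irreducible $\fg$-module form an irreducible $\fg_0$-module. Its highest $\fs$-weight is the difference of the first two entries of the highest weight. So Proposition~1 says:
\begin{equation}\label{star}
\text{An element of $\fh$ which commutes with $E$ commutes with $\fs$.}
\end{equation}
In particular, such an element vanishes if it has nonzero twist.

In this section we use the scalar product $(v,w)=\langle e^Kv,e^Kw\rangle$, which is defined because $K$ is locally nilpotent. Its adjoint $\dagger$ preserves $\fh$ and $\fg$, and agrees with $*$ on $\fs\oplus so(n)$. Since $e^{\ad K}P=P+2L+K$ is hermitean and positive, so is $P$ for $(\cdot,\cdot)$. It follows that $A_i^\dagger$ is a positive multiple of $B_i$. Rescaling the scalar product on the eigenspaces of $\tau$, we arrange that $A_i^\dagger=B_i$, and then $P_+^\dagger=K_+$.

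Call $X\in\fh$ a \emph{top charge} of degree $d\geq1$ if it commutes with $E$, $\fs$ and $so(n)$, and $[L,X]=dX$. There is then a unique $\fg$-map $S^d\fg\to\fh$ with $P^d\mapsto X$. For $u,v\in E$ we denote the images of $P^{d-1}u$ and (if $d\geq2$) $P^{d-2}uv$ by $u[X]$ and $uv[X]$. Thus, for $w\in E$,
$$[w,u[X]]=\omega(w,u)X,\qquad[w,uv[X]]=\omega(w,u)v[X]+\omega(w,v)u[X].$$
If $X=X^\dagger$, then $A_i[X]^\dagger=B_i[X]$ by uniqueness. The highest weight vector among the charges of $J$ is a top charge $Q$ of degree $m$, and we normalize it so that $Q=Q^\dagger$.

\claim{Proposition 3}{There are commuting top charges $Q_k=Q_k^\dagger$ of degrees $m_k=1+k(m-1)$, with $Q_0=P$ and $Q_1=Q$. With the notation $u_k=u[Q_k]$ and $(uv)_k=uv[Q_k]$, they satisfy
$$[Q_k,u_l]=0,\qquad[u_k,v_l]=\omega(u,v)Q_{k+l}.$$
The $Q_l$ also commute with the $(B_iB_j)_k$, $k\geq1$, and with an element $\Theta\in\fh$ for which
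$$[\Theta,B_{i,k}]=B_{i,k+2},\qquad[\Theta,(B_iB_j)_k]=2(B_iB_j)_{k+2}.$$}

\noindent{\it Proof.} Let $X,Y$ be commuting top charges. Then $[X,u[Y]]$ commutes with $E$ and has odd twist, so it vanishes. Consequently $[u[X],v[Y]]$ commutes with $E$, and is $\fs$-invariant. The only nonzero commutators of this form are therefore
$$C_{ij}(X,Y):=[A_i[X],B_j[Y]]=-[B_i[X],A_j[Y]]=C_{ji}(Y,X).$$
Apply $\ad\hat v$ to $[X,u[Y]]=0$. This expresses $[v[X],u[Y]]$ linearly through $uv\in S^2E$ and $[\hat v,u]\in\fg_0$. In neither of these spaces do the $\fs$-invariants contain the symmetric traceless square of $\CC^n$. So the symmetric part of $C_{ij}(X,Y)$ has the form $\delta_{ij}\,X\circ Y$.

The element $X\circ Y$ is a top charge of degree $\deg X+\deg Y-1$. It is hermitean if $X$ and $Y$ are, and it commutes with every top charge which commutes with $X$ and $Y$. We define $Q_{k+1}=Q\circ Q_k$.

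Call the pair $(X,Y)$ good if $C_{ij}(X,Y)$ is symmetric. For a good pair with $\deg X\geq2$, and $uv$ of twist $\pm2$, we have
\begin{equation}\label{quad}
[Y,uv[X]]=0,\qquad[w[Y],uv[X]]=\omega(w,u)\,v[X\circ Y]+\omega(w,v)\,u[X\circ Y],
\end{equation}
because in each equation the difference of the two sides commutes with $E$ and has nonzero twist. Let $\Xi=\frac12(B^2)_1$. If $(Q,Q_k)$ and $(Q,Q_l)$ are good, we commute $\Xi$ with $[A_{i,k},A_{j,l}]=0$ and obtain $C(Q_{k+1},Q_l)=C(Q_k,Q_{l+1})$.

The pair $(Q,Q_0)$ is good. If $(Q,Q_l)$ is good for all $l\leq k$, it follows that $C(Q_{k+1},Q_1)=C(Q_1,Q_{k+1})$, so that $(Q,Q_{k+1})$ is good. By induction, $C_{ij}(Q_k,Q_l)=C_{ij}(Q_{k+l},Q_0)=\delta_{ij}Q_{k+l}$ for all $k,l$.

Finally put $\Theta=[\Xi^\dagger,\Xi]$. \eref{quad} gives $[\Theta,Q_k]=0$, $[\Theta,B_{i,k}]=B_{i,k+2}$ and $[\Theta,A_{i,k}]=-A_{i,k+2}$. Then $[\Theta,(B_iB_j)_k]-2(B_iB_j)_{k+2}$ commutes with $E$ and has twist 2, so it vanishes. \qed

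A \emph{singleton} is the one-particle module of a free massless conformal field. It is the irreducible lowest weight module with $\sigma=(j,\dots,j,\pm j)$ and $\Delta=j+\frac n2$, where $j\leq\frac12$ if $D$ is odd \cite{Si}. These modules are unitary, and $P_\mu P_\mu=0$ on them. In a tensor product we write $p_a$ for $P$ acting on the $a$-th factor.

\claim{Proposition 4}{Let $\cM\subset V$ be an irreducible $\fh$-module of lowest twist $\tau_0$. Then $\cM$ embeds into a product $\cK_1\otimes\dots\otimes\cK_r$ of irreducible lowest weight $\fg$-modules, such that
$$Q_k=\sum_{a=1}^r\lambda_a^k\,p_a^{m_k}\qquad(\lambda_a\in\CC).$$
Here $r\leq2\tau_0/n$, the product has lowest twist $\tau_0$, and each $p_a$ is injective. At most one $\lambda_a$ is zero, and $\cK_a$ is a singleton if $\lambda_a\neq0$.}

\noindent{\it Proof.} (i) Let $R$ be the algebra generated by the $Q_k$ on $\cM$. The Lie algebra $\fh$ is generated by $Q$, $E$ and the $\hat v$. The first two commute with $R$, and so does $[\hat v,Q_k]=m_kv_k$. Hence $\fh$ acts by differential operators over $R$. In particular, the vectors killed by some power of a given $f\in R$ form a submodule. They are killed by $f$ itself, because $f$ commutes with $f^\dagger$. So $R$ is a domain and $\cM$ is torsion free. Let $R_0$ be the hermitean part of $R$, and $\FF_0$ its field of fractions.

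\smallskip

(ii) For a polynomial $f=\sum f_kz^k$ put $Q(f)=\sum f_kQ_k$ and $u(f)=\sum f_ku_k$. Consider the bilinear form $Q(ff')$ on $\FF_0[z]$. Let $f_1,\dots,f_r\in R_0[z]$ be orthogonal with $g_a=Q(f_a^2)\neq0$, and let $g=\prod g_a$. The operator
$$\ell=gP_+-\tfrac12\sum_a(g/g_a)\,B(f_a)^2$$
commutes with all $u(f_a)$. Therefore
$$[\ell^\dagger,\ell]=[gK_+,\ell]=g^2\tau-\sum_a(g^2/g_a)\big(B(f_a)\cdot A(f_a)+\tfrac n2g_a\big).$$
For $w$ of lowest twist this gives $\|\ell w\|^2=(\tau_0-\frac{rn}2)\|gw\|^2$. So the form has a finite rank $r\leq2\tau_0/n$, and its radical is an ideal generated by a polynomial $\chi$ of degree $r$.

If $f\in R_0[z]$ and $Q(f^2)=0$, then $A_i(f)$ commutes with its adjoint. It is also locally nilpotent, because it lowers the twist. Hence $u(f)=0$ for all $u\in E$, and $f$ lies in the radical. It follows that $\chi$ has no multiple roots, and that $u(f)=0$ for all $f\in(\chi)$.

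Let $\FF$ be a splitting field of $\chi$ over the fractions of $R$, with roots $z_1,\dots,z_r$. Differential operators extend uniquely to localizations and separable algebraic extensions, so $\fh$ acts on $\widetilde\cM=\FF\otimes_R\cM$. Let $e_a$ be the interpolation polynomials with $e_a(z_b)=\delta_{ab}$, and put $p_a=Q(e_a)\neq0$ and $u^{(a)}=u(e_a)$. Then
\begin{equation}\label{split}
Q_k=\sum_ap_az_a^k,\qquad u_k=\sum_az_a^ku^{(a)},\qquad[u^{(a)},v^{(b)}]=\delta_{ab}\,\omega(u,v)\,p_a .
\end{equation}

\smallskip

(iii) Commute the first of these equations with $\hat v$. The sequences $z_a^k$ and $kz_a^{k-1}$ are linearly independent, so
$$[\hat v,p_a]=v^{(a)},\qquad p_a[\hat v,z_a]=(m-1)z_av^{(a)}.$$
In the same way $[L,p_a]=p_a$. Thus $\lambda_a=z_ap_a^{1-m}$ commutes with $\fh$. The elementary symmetric functions of the $\lambda_a$ are fractions of $R$. Each of them maps some nonzero vector of $\cM$ into $\cM$, hence preserves $\cM$, and is a scalar by Schur's lemma. So $\lambda_a\in\CC$.

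\smallskip

(iv) We show that the constituents with $z_a\neq0$ are massless. Put $\Pi_a=(B^{(a)})^2/2p_a$ and
$$Y^{(a)}_{ij}=[N_j,B_i^{(a)}]-\delta_{ij}\Pi_a,\qquad
q_{ij,k}=(B_iB_j)_k-\sum_az_a^k\,B_i^{(a)}B_j^{(a)}/p_a\quad(k\geq1).$$
The map $S^d\fg\to\fh$ of a top charge kills $P^{d-2}P_\mu P_\mu$. Hence $[N_j,B_{i,k}]=(m_k-1)(B_iB_j)_k+\frac12\delta_{ij}(B^2)_k$. Evaluating the left side with \eref{split}, we find
$$\sum_az_a^k\,Y^{(a)}_{ij}=k(m-1)\,q_{ij,k}+\tfrac12\delta_{ij}\sum_lq_{ll,k}.$$
Take either the trace or the traceless part, and suppress the indices. The equation becomes $(m-1)(k+c)\,q_k=\sum_az_a^kY^{(a)}$ with a constant $c\geq0$.

So the $q_k$ span a finite-dimensional space over $\FF$. The $\FF$-linear map $\frac12\ad\Theta$ takes $q_k$ to $q_{k+2}$. By the Cayley--Hamilton theorem there are $c_l\in\FF$, not all zero, with $\sum_lc_lq_{k+2l}=0$ for all $k\geq1$. That is,
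$$\sum_az_a^k\,\Big(\sum_l\frac{c_l\,z_a^{2l}}{k+2l+c}\Big)\,Y^{(a)}=0 .$$
For $z_a\neq0$ the bracket is a nonzero rational function of $k$, and distinct exponentials are linearly independent over the rational functions. Hence $Y^{(a)}_{ij}=0$ whenever $z_a\neq0$.

\smallskip

(v) For such $a$, the operators $\ad N_j$ map $p_a$ to $B_j^{(a)}$, $B_i^{(a)}$ to $\delta_{ij}\Pi_a$, and $\Pi_a$ to $0$. Moreover, $p_a$ commutes with $E$, $\fs$ and $so(n)$. It is thus a highest weight vector with the weight of $P$, on which the negative simple root vectors act nilpotently. So there is a $\fg$-map $X\mapsto X^{(a)}$ from $\fg$ to the operators on $\widetilde\cM$, with $P^{(a)}=p_a$. It gives $P_+^{(a)}=\Pi_a$ and $K_+^{(a)}=(A^{(a)})^2/2p_a$.

The $\fg$-map
$$X\otimes X'\mapsto[X^{(a)}-\delta_{ab}X,\,X'^{(b)}]$$
vanishes on $P_+\otimes K_+$, because $\Pi_a-\delta_{ab}P_+$ commutes with $\FF$ and with all $u^{(b)}$. The product of two opposite long root vectors generates $\fg\otimes\fg$, so the map is zero. Thus the $X^{(a)}$ are commuting representations of $\fg$. If one root $z_a$ is zero, we define $X^{(a)}=X-\sum_{b\neq a}X^{(b)}$ for it. In either case we obtain a representation of $\fg^{\oplus r}$ with $\sum_aX^{(a)}=X$, since this equation holds for $X=P$.

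\smallskip

(vi) Let $\cM'$ be the $\fg^{\oplus r}$-module generated by $\cM$. It is cyclic, and $\cM$ embeds into any simple quotient $\cM''$ of it. The operators $K_+^{(a)}$ and $A_i^{(a)}$ lower the twist, which is bounded below by $\tau_0$ on $\widetilde\cM$. So they are locally nilpotent. The same holds for their conjugates under the diagonal group $SO(D)$, which acts on $\cM'$. These conjugates span all $K_\mu^{(a)}$ and all $M_{\mu\nu}^{(a)}$. Therefore $\cM''$ contains joint primaries, and by the Poincar\'e--Birkhoff--Witt theorem each copy of $so(D)$ acts locally finitely.

For $z_a\neq0$ we have $P^{(a)}_\mu P^{(a)}_\mu=0$. Applying $K_\nu^{(a)}K_\nu^{(a)}$ gives a quadratic equation for $H^{(a)}$ on the joint primaries of any given rotation type. Since $\sum_aH^{(a)}$ is diagonalizable, the $H^{(a)}$ have a common eigenvector among the joint primaries. So $\cM''$ is a product of irreducible lowest weight modules $\cK_a$.

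If $p_a$ had a kernel, it would be locally nilpotent on $\cK_a$. But
$$\det(Q_{k+l})_{0\leq k,l<r}=\prod_ap_a\prod_{a<b}(z_a-z_b)^2$$
is a nonzero element of $R$ and is injective on $\cM$. So $p_a$ is injective.

Finally let $\lambda_a\neq0$, and let $w\in\cK_a$ be primary of dimension $\Delta$ and type $\sigma$. Then
$$0=K_\mu P_\nu P_\nu w=2P_\nu\big([K_\mu,P_\nu]-n\delta_{\mu\nu}\big)w .$$
So the components $\rho$ of $\CC^D\otimes\sigma$ which are present at the first level of $\cK_a$ have $\gamma(\rho)=4\Delta-n$. The absent ones have $\gamma(\rho)=0$. The highest component is present because $P$ is injective, and this gives $\Delta=\sigma_1+\frac n2$.

Moreover, $C(\rho)$ takes at most two values. If $\sigma_i>|\sigma_{i+1}|$ for some $i$, one would get three values, by raising $\sigma_1$, raising $|\sigma_{i+1}|$, or lowering $\sigma_i$. So $\sigma=(j,\dots,j,\pm j)$. For odd $D$ and $j\geq1$, the component $\rho=\sigma$ would give a third value. Hence $\cK_a$ is a singleton. \qed

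\section{Solution of the Ward identities}
\label{Ward}

Higher spin Ward identities should force the momenta of the constituents to cancel in pairs \cite{MZ}. We turn this into an algebraic statement.

A \emph{species} $a$ is a pair $(\cK_a,\lambda_a)$ of a singleton and a nonzero number. Its conjugate is $\bar a=(\bar\cK_a,(-1)^{m+1}\lambda_a)$, where $\bar\cK_a$ belongs to the conjugate free field. Fix a finite set of species which is closed under conjugation. Let $\cA$ be the associative algebra generated on $\bigoplus_a\cK_a$ by $\fg$ and by $\lambda=\bigoplus_a\lambda_a$. We write $p$ for $P\in\cA$. Let $\fh'\subset\cA$ be the Lie algebra generated by the $\fg$-module of $\lambda p^m$.

A vector $u\in\cK_a$ is said to be \emph{at the point $x$} when we let $y\in\cA$ act on it as $y^x$. The free 2-point function gives a nondegenerate pairing $\beta(u,u')$ of vectors of conjugate species at distinct points. We put $\beta=0$ for all other pairs. Then $\beta(yu,u')=\beta(u,y^tu')$, where $y\mapsto y^t$ is the anti-automorphism of $\cA$ with $X^t=-X$ for $X\in\fg$ and $\lambda^t=(-1)^{m+1}\lambda$. All elements of $\fh'$ satisfy $y^t=-y$.

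After inverting $p$, a singleton becomes $\CC[p^{\pm1},B_1,\dots,B_n]\otimes U_a$, with $A_i=p\,\partial/\partial B_i$ and $P_+=B^2/2p$. Here $U_a$ is the space of primaries of lowest twist. The generators of $so(n)$ are sums of an orbital part $\pm(B_iA_j-B_jA_i)/p$ and of spin matrices $\Sigma_{ij}$, which act irreducibly on $U_a$.

Let $\cE$ be the finite-dimensional algebra generated by $\lambda$ and the $\Sigma_{ij}$. An element of $\cA$ which commutes with $E$ and has $L$-weight $d$ is of the form $p^d\varepsilon$ with $\varepsilon\in\cE$. For $D\geq4$ this holds because different singletons have inequivalent $U_a$, so that $\cE=\bigoplus_a\mathrm{End}\,U_a$. For $D=3$ it holds because the two singletons are the halves of the oscillator representation and have the same annihilator in $U(\fg)$.

Let $\cA_{\geq d}$ be the sum of the irreducible $\fg$-submodules of $\cA$ whose largest $L$-weight is at least $d$. By what was just said, it has finite codimension.

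\claim{Proposition 5}{For large $d$, $\fh'$ contains $y-y^t$ for all $y\in\cA_{\geq d}$.}

\noindent{\it Proof.} Put $\cE_d=\{\varepsilon\in\cE:p^d\varepsilon\in\fh'\}$. Suppose first that $\varepsilon\in\cE_d$ is a power of $\lambda$. Since $P_\mu P_\mu=0$, rotations turn $p^d\varepsilon$ into $\varepsilon$ times any homogeneous polynomial of degree $d$ in the momenta. Applying $\fs$, we see that $\fh'$ contains $p^{d-k}\varepsilon$ times any symmetrized monomial of degree $k\leq d$ in $A=A_1$ and $B=B_1$. Now
$$[A,B]=p,\qquad[A^3,B^3]-3[ABA,BAB]=3p^3 .$$
So if $\varepsilon'\in\cE_{d'}$ is another power of $\lambda$, then $\varepsilon\varepsilon'\in\cE_{d+d'-1}$. For $d,d'\geq3$ also $\varepsilon\varepsilon'\in\cE_{d+d'-3}$.

Thus $\lambda^k\in\cE_{m_k}$ for all $k\geq1$. For even $k$, moreover, $\lambda^k\in\cE_d$ for all odd $d$ with $m_k-k+2\leq d\leq m_k$. For large odd $d$, this range condition holds for arbitrarily many consecutive even $k$. As $\lambda$ is invertible, $1\in\cE_d$ for all large odd $d$.

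Let $i\neq j$. Commuting $p^{d'-2}A_j^2$ with $p^{d''-2}B_iB_j$ shows that $p^{d-2}B_iA_j\in\fh'$ for large odd $d$. The commutator $[N_i,p^{d-1}A_j]$ is a combination of such terms and $\pm p^{d-1}\Sigma_{ij}$. So $\Sigma_{ij}\in\cE_{d-1}$.

For arbitrary $\varepsilon\in\cE$, the operator $[N_i,\varepsilon]$ has twist 1 and commutes with $p$ and the $B_l$. It is therefore determined by its commutators with the $A_l$, and one finds
$$[N_i,p^d\varepsilon]=p^{d-1}\sum_lB_l\,\big(d\,\delta_{il}\,\varepsilon\pm[\Sigma_{il},\varepsilon]\big).$$
For large $d$ the bracket defines an invertible map of $\CC^n\otimes\cE_d$. Hence $\fh'$ contains $p^{d-1}B_l\,\varepsilon$, and by $\fs$-invariance $p^{d-1}A_l\,\varepsilon$, for all $\varepsilon\in\cE_d$. The identity
$$[p^{d-1}A\varepsilon,p^{d'-1}B\varepsilon']+[p^{d'-1}A\varepsilon',p^{d-1}B\varepsilon]=p^{d+d'-1}(\varepsilon\varepsilon'+\varepsilon'\varepsilon)$$
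then shows that anticommutators of $\cE_d$ and $\cE_{d'}$ lie in $\cE_{d+d'-1}$, for large $d,d'$. Their commutators lie in $\cE_{d+d'}$.

Taking $\varepsilon'=1$, we see that for large $d$ the space $\cE_d$ depends only on the parity of $d$. The sum of the two limit spaces is an associative algebra which contains the $\Sigma_{ij}$ and all high powers of $\lambda$, so it is $\cE$. Since $\varepsilon^t=(-1)^{d+1}\varepsilon$ on $\cE_d$, the two spaces are the full eigenspaces of $t$ in $\cE$. So $\fh'$ contains all highest weight vectors of the antisymmetric part of $\cA_{\geq d}$. \qed

\claim{Proposition 6}{Let $u_b\in\cK_{a_b}$ be finitely many vectors at points $x_b$, such that those with the same species and point are linearly independent. Let $\ell_b$ be linear functionals with $\sum_b\ell_b(yu_b)=0$ for all $y\in\fh'$. Then $\ell_1$ is a linear combination of the functionals $\beta(\cdot,u_b)$.}

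\noindent{\it Proof.} The modules $\cK_a$ at the various points are simple $\cA$-modules with only scalar endomorphisms. They are pairwise inequivalent. Indeed, the special conformal generators centred at two different points generate $\fg$, so they cannot both act locally nilpotently on an infinite-dimensional simple module. By Jacobson's density theorem, the map $y\mapsto(yu_b)_b$ from $\cA$ to $\bigoplus_b\cK_{a_b}$ is onto. Let $I$ be its kernel.

The map remains onto on $\cA_{\geq d}$, for every $d$. To see this, note that by density the operators of finite rank on the simple modules embed equivariantly into the dual of $\cA$. Those which annihilate $\cA_{\geq d}$ form a finite-dimensional $\fg$-module. Their ranges span a finite-dimensional invariant subspace, so they are zero.

Put $f(y)=\sum_b\ell_b(yu_b)$. By Proposition~5, $f(y)=f(y^t)$ on $\cA_{\geq d}$ for large $d$. Given $c\in I$ and $v\in\cK_{a_1}$, choose $d'$ so large that $c^t\cA_{\geq d'}\subset\cA_{\geq d}$. Choose $y\in\cA_{\geq d'}$ with $yu_1=v$ and $yu_b=0$ for $b\neq1$. Then
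$$\ell_1(c^tv)=f(c^ty)=f(y^tc)=0 .$$
Therefore $(v,y)\mapsto\ell_1(y^tv)$ is an invariant pairing of $\cK_{a_1}$ with $\cA/I=\bigoplus_b\cK_{a_b}$. At distinct points, such a pairing is a conformal 2-point function compatible with $\lambda$, hence a multiple of $\beta$. At equal points it vanishes, because $H>0$. Now put $y=1$. \qed

If all points coincide, the proposition says that $\fh'$ acts on every finite set of vectors like $\bigoplus_a\mathfrak{gl}(\cK_a)$. So the module $\cM$ of Proposition~4 is invariant under this larger algebra. It therefore has the form $\cM^\circ\otimes\cL$. Here $\cL$ is the factor with $\lambda_a=0$, or $\CC$ if there is none, and $\cM^\circ$ is a submodule of the product of the remaining factors. By Schur--Weyl duality, $\cM^\circ$ has an invariant complement, on which we extend the correlation functions by zero.

We call $\cL$ the \emph{spectator} and the other factors the \emph{slots} of $\cM$. Consider fields $v_i$ from such modules, each a product of slot vectors and a spectator vector. A \emph{graph} $\pi$ is a pairing of all slots, in which each line joins conjugate species at different points. Let $W_\pi$ be the product of the propagators $\beta$ over its lines.

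\claim{Proposition 7}{Every correlation function has the form
$$\langle v_1(x_1)\cdots v_k(x_k)\rangle=\sum_\pi c_\pi W_\pi .$$
The coefficients depend only on the spectator vectors and on the positions of the fields with nontrivial spectator. The forms $W_\pi$, together with those obtained by inserting $P$ into one of the lines, are linearly independent.}

\noindent{\it Proof.} Fix the points and the spectator vectors. The correlation function is then a multilinear form $F(u_1,\dots,u_q)$ in the slot vectors, and it is $\fh'$-invariant by \eref{ward}. Proposition~6 gives
$$F(\cdot,u_2,\dots,u_q)=\sum_bF_b\;\beta(\cdot,u_b)$$
whenever $u_2,\dots,u_q$ are independent as required there. The sum runs over the slots which can be joined to the first. By density, the functionals $\beta(\cdot,u_b)$ are then independent, so the coefficients $F_b$ are unique.

Restrict the $u_b$ to subspaces of large finite dimension. Then $F_b$ is regular outside a set of codimension at least two, so it is a polynomial. By homogeneity it does not depend on $u_b$ and is linear in the other vectors. By uniqueness it is again $\fh'$-invariant, and the expansion follows by induction.

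For generic $u_b$, the vectors $u_b$ and $Pu_b$ together are independent. So the same induction proves the asserted linear independence. If $v_i$ has trivial spectator, then $\partial/\partial x_i^\mu$ acts as $P_\mu$ on its slots, both in the correlation function and in $W_\pi$. Hence $c_\pi$ does not depend on $x_i$. \qed

\section{Identification of the free fields}
\label{Free}

\claim{Theorem 1}{Let $J\neq0$ be a real current of spin $s\geq3$ in a theory in $D\geq3$ dimensions. Then $T=T_0+T'$ is a sum of real currents of spin two, with $T_0\neq0$, such that the following holds.

(a) $T_0$ and $J$ have the joint correlation functions of the stress tensor and a bilinear current of finitely many free massless fields. These are scalars, spinors and, only for even $D$, field strengths of degree $D/2$.

(b) All correlation functions of $T_0$, $J$ and $T'$ factorize into one of $T_0$ and $J$ and one of $T'$.

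(c) If $T'=0$, the whole theory is free. This is the case if $T$ is the only current of spin two, up to a factor.}

\noindent{\it Proof.}
\step{The components of $T$.} Let $T_{--}$ be the component of $T$ with $S=2$. It has twist $n$. Let $t\neq0$ be its projection onto an irreducible $\fh$-module $\cM$ on which $Q\neq0$. In Proposition~4 we have $r\leq2$. The case $r=1$ is impossible, because the primaries of a singleton have twist $n/2$. So $r=2$ and $\tau_0=n$.

One factor is a singleton, so both have lowest twist $n/2$. Hence $t\in\CC[p_1,p_2]\otimes U_1\otimes U_2$, where $U_a$ again denotes the primaries of lowest twist. The lowest $L$-weights are positive, so this is a unitary module for $K,L,P$. As $Kt=0$, the vector $t$ is not divisible by $P=p_1+p_2$. But $Qt=(\lambda_1p_1^m+\lambda_2p_2^m)t$ is divisible by $P$, by Proposition~2(a) and the minimality of the twist. Hence $\lambda_2=(-1)^{m+1}\lambda_1$, and both factors are singletons.

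Since $t$ is $so(n)$-invariant and has $S=2$, they are conjugate, with $j\leq1$. By Schur's lemma and the tensor product rule for $sl_2$, the vector $t$ is unique up to a factor. We normalize the embedding so that $t$ becomes the stress tensor of one complex free field under $u\otimes u'\mapsto\wick{\varphi_u\bar\varphi_{u'}}$.

Components with the same pair $\alpha=\{a,\bar a\}$ of species generate isomorphic modules, and their sum generates a single copy $\cM_\alpha$. Thus
$$T=T_0+T',\qquad T_0=\sum_\alpha T_\alpha,\qquad T_\alpha\in\cM_\alpha ,$$
where the sum is finite and $T'$ lies in modules with $Q=0$. By Proposition~2(b), $J\in\bigoplus_\alpha\cM_\alpha$, so $T_0\neq0$. This sum of modules is invariant under conjugation, so $T_0$ and $T'$ are real.

We call the fields in the $\cM_\alpha$ \emph{bilinears}. If $a\neq\bar a$, then $\cM_\alpha=\cK_a\otimes\cK_{\bar a}$. If $a=\bar a$, then $\cM_\alpha$ is the symmetric or antisymmetric square which contains $t$. In that case $\varphi,\bar\varphi$ form a doublet under a flavour group, and $\cM_\alpha$ corresponds to the invariant Wick products. The group is $O(2)$ if $\varphi$ consists of two real fields. Otherwise it is $Sp(1)$, which happens only for spinors.

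\step{The coefficients.} Insert $T(x)$ into $\langle v_1(x_1)\cdots v_k(x_k)\rangle$, and take the flux around $x_1$ which produces $Pv_1$. Assume that $v_1$ has trivial spectator or that $T'=0$. Then $T'$ does not contribute, because by Proposition~7 its correlation function is regular at $x=x_1$.

In a graph containing $T_\alpha(x)$, the two lines ending at $x$ form a free 3-point function $\langle T\varphi\bar\varphi\rangle$. Its flux vanishes unless exactly one of the two fields sits at $x_1$. In that case the flux is the propagator with $P$ inserted. So the flux is $\sum c_{\pi,e}W_\pi^e$. Here $e$ runs through the lines of $\pi$ at $x_1$, and $W^e_\pi$ has $P$ inserted into $e$. The number $c_{\pi,e}$ is the coefficient of the graph in which $e$ is subdivided by a bilinear, in a normalization which does not depend on the theory. It is zero if the species of $e$ does not occur in $T$. (Graphs which differ by exchanging two equal slots of a bilinear are counted as one.)

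Let $l_1$ be the spectator vector of $v_1$. Comparing with the expansion for $Pv_1$, we obtain from linear independence
\begin{equation}\label{subdiv}
c_{\pi,e}=c_\pi,\qquad c_\pi(Pl_1,\dots)=0 .
\end{equation}

The graphs for bilinears and $T'$ are unions of cycles. By \eref{subdiv}, every cycle can be shortened to length two without changing the coefficient. By the cluster property, a cycle of length two splits off as a 2-point function. On $\cM_\alpha$, this is some multiple $\nu_\alpha$ of the 2-point function for one complex free field.

This proves (b). It also shows that the correlation functions of the bilinears are polynomials in the $\nu_\alpha$, which for positive integers $\nu_\alpha$ are those of $\nu_\alpha$ complex free fields.

\step{Reality.} Let $t\in\cM_\alpha$ be the component of $T_{--}$, and $X=p_1^{2m-1}+p_2^{2m-1}$. The quotient $(t,Xt)/(t,t)$ is the same for all conformally invariant scalar products on $\cM_\alpha$, because the multiplet of $t$ occurs only once. For the Fock scalar product it is positive. On the other hand,
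$$\lambda_a^2\,(t,Xt)=(t,Q_2t)=\|B_1[Q]\,t\|^2\geq0 .$$
So $\lambda_a$ is real. Hence $\fh$ has the same adjoints for the Fock scalar product as for that of $V$, and the two are proportional on $\cM_\alpha$. The 2-point functions are proportional too, so the two conjugations agree up to a factor. The factor is $1$, because $T$ is real.

\step{Integrality.} We use null vectors in the manner of \cite{NST,BNRT}. Fix $x$ on the unit sphere, and let $\Pi$ be the projection onto the energies below a large bound. The coefficients of the individual creation and annihilation operators in $\varphi_u(x)$ are linearly independent functionals of $u$. So for a one-particle vector $f$ of finite energy we can choose $u$ such that $\varphi_u(x)$ equals the creation operator $a^*(f)$, up to modes above the bound. Likewise we choose $u'$ such that $\bar\varphi_{u'}(x)$ equals $b^*(g)$ up to such modes.

Let $w\in\cM_\alpha$ be the projection of $u\otimes u'$, and put $Z(f,g)=\Pi\,w(x)\,\Pi$. In a free theory, $Z(f,g)$ creates a flavour singlet pair in the states $f,g$, as long as the energy stays below the bound. In our theory, the scalar products of the vectors $Z\cdots Z\,\Omega$ are finite sums of expansion coefficients of correlation functions. They are therefore obtained from the free ones by polynomial interpolation in the $\nu_\alpha$.

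Put $N=\nu_\alpha$ if $a\neq\bar a$, and $N=2\nu_\alpha$ if $a=\bar a$. Take orthonormal $f_i,g_j$. The vector $\det(Z(f_i,g_j))_{i,j\leq k}\,\Omega$ for bosons, or $Z(f_1,g_1)^k\Omega$ for fermions, has a norm square which is a positive multiple of
$$N(N-1)\cdots(N-k+1).$$
This is nonnegative for all $k$ only if $N\in\NN_0$. In the case of $Sp(1)$, the vectors $Z(f_1,f_1)^k\Omega$ show in the same way that $\nu_\alpha\in\NN_0$. So there are $N$ real fields in the case of $O(2)$, and $\nu_\alpha$ complex fields in all other cases. This proves (a).

\step{The remaining fields.} Let $T'=0$. Then \eref{subdiv} holds for all fields. Since $P$ is injective on a nontrivial spectator, and the 2-point function is nondegenerate, all spectators are trivial and all species occur in $T$. The coefficients $c_\pi$ are thus constants. By the cluster property they are multiplicative over disjoint unions of graphs.

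Let $G$ be the group of flavour transformations of the free fields just found which fix the bilinears. It is a product of unitary, orthogonal and symplectic groups. Let $\cM_1,\cM_2,\dots$ be the irreducible summands of $V$ other than $\CC\Omega$ and the $\cM_\alpha$. A flavour tensor $\theta_i$, with one index for each slot of $\cM_i$, defines Wick polynomials
$$u_1\otimes\dots\otimes u_r\;\mapsto\;\theta_i^{I_1\dots I_r}\;\wick{\varphi_{I_1,u_1}\cdots\varphi_{I_r,u_r}}\,.$$
We have to choose the $\theta_i$ so that all graph coefficients agree with those of our theory. The argument is modelled on \cite{DGLRS}.

Fix $i_1,\dots,i_k$. Let $\pi$ be a pairing of the slots of $\cM_{i_1},\dots,\cM_{i_k}$ into conjugate pairs, where now two slots of the same field may be paired. By \eref{subdiv} and (a), it is enough to match the coefficient of the graph with exactly one bilinear on each line of $\pi$.

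Choose orthonormal one-particle vectors $f_b$, one for each slot, and put $\Psi_\pi=\prod_{(b,b')\in\pi}Z(f_b,f_{b'})\,\Omega$. Choose points in the unit ball and slot vectors with $\langle f_{b'},e^{x_b\cdot P}u_b\rangle=\delta_{bb'}$. Then only the graph in question contributes to
$$\hat c_\pi=\langle\Psi_\pi,v_1(x_1)\cdots v_k(x_k)\Omega\rangle ,$$
and it does so with the same nonzero factor in both theories.

In the free theory, $\Psi_\pi$ is the product of the states $f_b$ with an invariant flavour tensor $\delta_\pi$, and $\hat c_\pi=\langle\delta_\pi,\theta_{i_1}\otimes\dots\otimes\theta_{i_k}\rangle$. The $\Psi_\pi$ have the same scalar products in both theories. So every linear relation among the $\delta_\pi$ holds also for the $\Psi_\pi$ of our theory. By the first fundamental theorem of invariant theory \cite{W}, the $\delta_\pi$ span the $G$-invariant tensors. Hence there is a unique invariant tensor $\Gamma_{i_1\dots i_k}$ which, substituted for $\theta_{i_1}\otimes\dots\otimes\theta_{i_k}$, reproduces the coefficients of our theory.

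By uniqueness, these tensors are symmetric under permutations of the fields. So they define a $G$-invariant linear functional $\Gamma$ on the algebra $\mathcal P$ of polynomials in the components of all $\theta_i$. It is multiplicative on $\mathcal P^G$, because this subalgebra is spanned by the graph coefficients. Averaging over $G$ shows that $\Gamma$ annihilates the ideal generated by all $y-\Gamma(y)$, $y\in\mathcal P^G$. This ideal is therefore contained in a maximal ideal. Since $\mathcal P$ has countable dimension, the residue field is $\CC$. The resulting values of the $\theta_i$ prove (c). \qed

\section{Application: Accumulation of twists}
\label{Twist}

It remains to treat theories without higher spin currents. Finitely many partial waves of lowest twist produce a logarithmic singularity, and we show that a discrete set of exponents in the crossed channel cannot reproduce it. As in \cite{vR}, we continue analytically in the logarithm of a cross ratio. The positive quantity which we use is the double discontinuity of \cite{CH}.

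\claim{Proposition 8}{If a theory has no current of spin $s\geq3$, then the set of twists of its primaries has an accumulation point at an integer not exceeding $2D+4$. Infinitely many twists lie below $2D+4$.}

\noindent{\it Proof.} (i) Only finitely many conformal multiplets contain $so(n)$-invariant vectors of twist at most $n$. Indeed, consider a multiplet of type $\sigma\neq0$, and let $q$ be the number of $i$ with $|\sigma_i|=\sigma_1$. Positivity of $\gamma$ in \eref{gram} gives $\Delta-\sigma_1\geq D-q-1$. The vectors of lowest twist have $so(n)$-type $(\sigma_2,\sigma_3,\dots)$, and each further unit of twist supplies at most one vector index. So an invariant vector has twist at least
$$\Delta-\sigma_1+\sum_{i\geq2}|\sigma_i|\;\geq\;n+(q-1)(\sigma_1-1)+\sum_{i>q}|\sigma_i| .$$
This leaves scalars with $\Delta\leq n$, forms with $\Delta\leq D-1$, and currents, which have $s\leq2$. All of them have $\Delta\leq D$, so their number is finite. Within one multiplet, the vectors of a given twist form a finitely generated $\CC[P]$-module.

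\smallskip

(ii) We restrict the fields to the $1$-$2$-plane, with coordinates $z,\bar z$. The components of $T$ are then quasiprimary for $sl_2\oplus sl_2$, with weights $h$ and $\bar h$ given by $L$ and $\tau/2$.

The trace of $T_{\mu\nu}(x)$, $|x|=1$, over the space spanned by the components of $T$ is rotation covariant. So it equals $c\,(x_\mu x_\nu-\delta_{\mu\nu}/D)$, and $c\neq0$ because the trace of $H$ is not zero. Hence $T_{--}(1)$ has nonzero trace on some eigenspace of $S$ in this space. Let $(h_0,\bar h_0)$ be its weights. Then $4h_0$ is an integer, and $4h_0\leq2D+4$.

Choose an orthonormal basis $O_a$ of this eigenspace with hermitean $O_a(1)$, and put
$$F(z,\bar z)=\sum_{a,b}\langle O_b,O_b(1)O_a(z,\bar z)O_a\rangle=\sum_{a,b}\langle O_b,O_a(1)O_a(1-z,1-\bar z)O_b\rangle .$$
The first expression is a series in the monomials $z^{h-2h_0}\bar z^{\bar h-2\bar h_0}$, with $h,\bar h\geq0$ and nonnegative coefficients. The second is such a series in $1-z$ and $1-\bar z$. By (C) and positivity, both converge for independent $z,\bar z\in(0,1)$, and by analyticity they agree there.

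Only $so(n)$-invariant states contribute to the first series, and $T_{--}$ does contribute. By (i), there is a smallest positive weight $\bar h_1\leq n/2$ in it. If $\bar h_1$ is not isolated among the weights which occur, then by (i) the spectrum of $\tau$ accumulates at $n$. Every eigenvalue of $\tau$ exceeds the twist of a primary by a nonnegative integer, so in this case we are done. We may thus assume that all larger weights are at least $\bar h_2>\bar h_1$.

\smallskip

(iii) Put $w=1-z$ and $G(w,\bar z)=\bar z^{2\bar h_0}F$. The two expansions read
\begin{equation}\label{cross}
G(w,\bar z)=c_0(1-w)^{-2h_0}+\bar z^{\bar h_1}f(w)+\mathcal R(w,\bar z)=\sum_\eta b_\eta(\bar z)\,w^\eta ,
\end{equation}
where $b_\eta\geq0$ and $\eta=h-2h_0$. By (i), $(1-w)^{2h_0}f(w)$ is a finite sum of chiral partial waves $z^h\,{}_2F_1(h,h;2h;z)$, $h>0$, with positive coefficients. Hence
$$f(w)=f_2(w)-f_1(w)\log w,\qquad f_1(0)>0,$$
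with $f_1,f_2$ holomorphic in the unit disc.

Write $w=e^{-\zeta}$. \eref{cross} continues $\mathcal R$ holomorphically to $\mathrm{Re}\,\zeta>0$. Let $\bar z\leq\frac12$. For $\mathrm{Re}\,\zeta\geq1$, positivity of the two series gives
$$|w^{2h_0}G(w,\bar z)|\leq G(e^{-1},\bar z)\leq G(e^{-1},\tfrac12).$$
So $w^{2h_0}\mathcal R/\zeta$ is bounded on this half-plane, uniformly in $\bar z$. For real $\zeta\geq1$ it is bounded by a constant times $\bar z^{\bar h_2}$, because there $0\leq\mathcal R\leq(2\bar z)^{\bar h_2}G(w,\frac12)$. The two-constants theorem, applied to the two quadrants, yields
$$|w^{2h_0}\mathcal R/\zeta|\leq\mathrm{const}\cdot\bar z^{\,\bar h_2(1-\frac2\pi|\arg(\zeta-1)|)}.$$
We fix $\xi$ so large that the exponent exceeds $\bar h_1$ on the segment $\zeta=\xi+iy$, $|y|\leq2\pi$. On this segment, $\bar z^{-\bar h_1}\mathcal R\to0$ uniformly as $\bar z\to0$.

\smallskip

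(iv) Apply to \eref{cross} the two functionals
$$\tfrac12G(\xi)-\tfrac14G(\xi+2\pi i)-\tfrac14G(\xi-2\pi i)\qquad\text{and}\qquad\frac i4\int_{-2\pi}^{2\pi}\mathrm{sign}(y)\,G(\xi+iy)\,dy ,$$
where $G$ is regarded as a function of $\zeta$. They map $w^\eta$ to $e^{-\eta\xi}\sin^2\pi\eta$ and to $e^{-\eta\xi}\sin^2(\pi\eta)/\eta$, respectively, the latter being $0$ at $\eta=0$. Both annihilate $w^k$ and $w^k\log w$ for all $k\in\NN_0$, except that the second maps $\log w$ to $\pi^2$. Therefore, as $\bar z\to0$,
$$\bar z^{-\bar h_1}\sum_\eta b_\eta\,e^{-\eta\xi}\sin^2\pi\eta\;\to\;0,\qquad
\bar z^{-\bar h_1}\sum_\eta b_\eta\,e^{-\eta\xi}\,\frac{\sin^2\pi\eta}\eta\;\to\;-\pi^2f_1(0)<0 .$$
If no exponent $\eta$ were in some interval $(-\epsilon,0)$, the second sum would be at least $-1/\epsilon$ times the first, a contradiction.

So the spectrum of $2L$ accumulates at $4h_0$ from below. A rotation takes $2L$ to $\tau$. Hence the twists of the primaries accumulate from below at an integer not exceeding $4h_0$. \qed

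Together with Theorem~1, this gives the main result.

\claim{Theorem 2}{A theory in $D\geq3$ dimensions is either free, or the set of twists of its primaries accumulates at an integer not exceeding $2D+4$. The following are equivalent.

(a) The theory is free.

(b) All scaling dimensions lie in $\frac12\ZZ$.

(c) The scaling dimensions take finitely many values modulo $\ZZ$.

(d) There are only finitely many distinct twists below $2D+4$.}

\noindent{\it Proof.} Consider the decompositions $T=T_0+T'$ which Theorem~1 provides for the various $J$, and also the trivial one with $T_0=0$. By Theorem~1(a), the norm of $T_0$ takes only finitely many values below that of $T$. Choose a decomposition for which it is maximal. If $T'=0$, the theory is free.

Otherwise let $V'$ be the space of fields in the iterated operator product expansions of $T'$. The factorization of Theorem~1(b) was proved for all bilinears, and by (C) it extends from $T'$ to $V'$. In particular the charges of $T_0$ vanish on $V'$. So $V'$ is a theory with stress tensor $T'$.

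Suppose that $V'$ contains a current of spin $s\geq3$. Then Theorem~1 splits off a further free part, $T'=T_1+T''$. The bilinears of each of the two free parts include the usual current of spin four, whose top charge acts on them as $p_1^3+p_2^3$. The top charge of the sum of these two currents is injective on both sets of bilinears, and it annihilates $T''$. The decomposition belonging to this sum is thus $(T_0+T_1)+T''$, contradicting maximality.

So Proposition~8 applies to $V'$. This proves the first statement and (d)$\,\Rightarrow\,$(a). The implications (a)$\,\Rightarrow\,$(b)$\,\Rightarrow\,$(c)$\,\Rightarrow\,$(d) are immediate. \qed

The restriction to $D\geq3$ is necessary, as the minimal models show. So is the stress tensor: a generalized free field has a discrete twist spectrum, but for generic scaling dimension it is not built from massless fields. We make no statement about theories without a stress tensor. Nor have we shown that the map to Wick polynomials can be chosen to respect the conjugation of all fields, or identified its image with the invariants of a gauge group.

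\medskip

In a GCI theory all bosonic scaling dimensions are integers. If the theory has a stress tensor and finite multiplicities, it is therefore free. A rational 6-point structure which Wick polynomials cannot reproduce, of the kind examined in \cite{NRW}, cannot be completed to such a theory, whether or not it passes the positivity tests at six points.

\begin{thebibliography}{99}\small

\bibitem{AD} V.~Alba, K.~Diab, Constraining conformal field theories with a higher spin symmetry in $d>3$ dimensions, arXiv:1510.02535.

\bibitem{BNRT} B.~Bakalov, N.M.~Nikolov, K.-H.~Rehren, I.~Todorov, Unitary positive-energy representations of scalar bilocal quantum fields, arXiv:math-ph/0604069.

\bibitem{BPST} N.~Boulanger, D.~Ponomarev, E.~Skvortsov, M.~Taronna, On the uniqueness of higher-spin symmetries in AdS and CFT, arXiv:1305.5180.

\bibitem{CH} S.~Caron-Huot, Analyticity in spin in conformal theories, arXiv:1703.00278.

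\bibitem{DGLRS} J.~Draisma, D.~Gijswijt, L.~Lov\'asz, G.~Regts, A.~Schrijver, Characterizing partition functions of the vertex model, arXiv:1102.4985.

\bibitem{E} M.~Eastwood, Higher symmetries of the Laplacian, Ann.\ Math.\ {\bf161} (2005) 1645.

\bibitem{FKPS} A.L.~Fitzpatrick, J.~Kaplan, D.~Poland, D.~Simmons-Duffin, The analytic bootstrap and AdS superhorizon locality, arXiv:1212.3616.

\bibitem{KZ} Z.~Komargodski, A.~Zhiboedov, Convexity and liberation at large spin, arXiv:1212.4103.

\bibitem{KQR} P.~Kravchuk, J.~Qiao, S.~Rychkov, Distributions in CFT II. Minkowski space, arXiv:2104.02090.

\bibitem{MZ} J.~Maldacena, A.~Zhiboedov, Constraining conformal field theories with a higher spin symmetry, arXiv:1112.1016.

\bibitem{NRW} C.~Neumann, K.-H.~Rehren, L.~Wallenhorst, New methods in conformal partial wave analysis, arXiv:1112.3512.

\bibitem{N} N.M.~Nikolov, Vertex algebras in higher dimensions and globally conformal invariant quantum field theory, arXiv:hep-th/0307235.

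\bibitem{NRT} N.M.~Nikolov, K.-H.~Rehren, I.~Todorov, Harmonic bilocal fields generated by globally conformal invariant scalar fields, arXiv:0704.1960.

\bibitem{NST} N.M.~Nikolov, Ya.S.~Stanev, I.~Todorov, Four dimensional CFT models with rational correlation functions, arXiv:hep-th/0110230.

\bibitem{NT} N.M.~Nikolov, I.~Todorov, Rationality of conformally invariant local correlation functions on compactified Minkowski space, Commun.\ Math.\ Phys.\ {\bf218} (2001) 417.

\bibitem{PQR} S.~Pal, J.~Qiao, S.~Rychkov, Twist accumulation in conformal field theory and applications, arXiv:2207.04893.

\bibitem{vR} B.C.~van~Rees, Theorems for the lightcone bootstrap, arXiv:2412.06907.

\bibitem{Si} W.~Siegel, All free conformal representations in all dimensions, Int.\ J.\ Mod.\ Phys.\ A {\bf4} (1989) 2015.

\bibitem{St} Ya.S.~Stanev, Constraining conformal field theory with higher spin symmetry in four dimensions, arXiv:1307.5209.

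\bibitem{W} H.~Weyl, {\it The Classical Groups}, Princeton University Press, 1939.

\end{thebibliography}

\end{document}
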